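\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Gd}{\mathfrak{G}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Fc}{\mathcal{F}}
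\newcommand{\Et}{\mathbf{E}_{\mathbf{t}}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sk}{\mathsf{k}}
\newcommand{\sv}{\mathsf{v}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\wt}{\widetilde}
\newcommand{\scp}[2]{\langle #1,#2\rangle}

\title{\bfseries\scshape Extremal statistics of eigenvectors of random regular graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the size and the fluctuations of the largest entries of bulk eigenvectors of a random $d$-regular graph on $N$ vertices, for every fixed $d\ge3$. The extremal process of an eigenvector with prescribed index is asymptotically Poisson. Its sup-norm is therefore $(1+o(1))\sqrt{2\log N/N}$, with the Gumbel fluctuations predicted by the random wave model. We also find the leading order of the largest entry among all eigenvectors in a bulk interval. It is $2\sqrt{\log N/N}$ for $d\ge5$, while for $d=3,4$ the constant can be random and is then set by the short cycles of the graph. The proofs rest on a Stein identity with relative error, derived from a single edge switching.
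\end{abstract}

\section{Introduction and main results}

Berry \cite{Ber77} proposed to describe the eigenfunctions of a chaotic system by Gaussian random waves. The largest value of an eigenfunction is a demanding test of this model, because it is decided by the far tail of the value distribution. Numerical studies support the prediction, and also find unusually large values on states scarred by periodic orbits \cite{ABST99,LTBM08}. Random regular graphs of fixed degree $d$ are a standard discrete setting for these questions. The relevant random wave \cite{Elo08,Elo09} at energy $E=2\sqrt{d-1}\cos\vartheta$ is the centered Gaussian field on the $d$-regular tree whose covariance at distance $n$ is the spherical function
\begin{equation}\label{eq:omega}
\omega_E(n)=\frac{1}{(d-1)^{n/2}}\Big(\cos n\vartheta+\frac{d-2}{d}\,\frac{\cos\vartheta\sin n\vartheta}{\sin\vartheta}\Big),
\qquad |\omega_E(n)|\le\frac{1+\frac{d-2}{d}n}{(d-1)^{n/2}} .
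\end{equation}
The last bound is strictly decreasing in $n$ and decays exponentially. One thus expects the largest entries of an eigenvector to behave like the largest of $N$ independent standard Gaussians $g_i$, for which
\begin{equation}\label{eq:iid}
\Pb\Big(\max_{i\le N}g_i^2-b_N\le x\Big)\xrightarrow[N\to\infty]{}\e^{-\e^{-x/2}},
\qquad b_N=2\log N-\log\log N-\log\pi .
\end{equation}
The same limit is suggested by the conjecture, recorded in \cite[Section 9]{OVW16}, that the nontrivial eigenvectors of a random regular graph behave like uniform points of the sphere.

The typical entries are by now well understood. For polynomially growing degree, bulk eigenvectors are asymptotically normal \cite{BoHY17}. For fixed degree, Backhausz and Szegedy \cite{BS19} proved that almost eigenvectors converge locally to Gaussian waves of some variance in $[0,1]$. The variance was shown to be one at the edge in \cite{HHY25}, and recently in the bulk by He, Huang and Wang \cite{HHW26}, who also control fourth moments with a polynomial error and deduce bulk universality of the eigenvalues; see also \cite{OAI26} for the latter. These results do not see events of probability $1/N$. To our knowledge the best bound on the sup-norm at fixed degree is $(\log N)^C/\sqrt N$ with a large constant $C$, proved for large $d$ in \cite{BHY19} and for all $d\ge3$ by Huang and Yau \cite{HY24}.

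The analogue of \eqref{eq:iid} for eigenvectors was recently established for Wigner matrices: at the edge in \cite{BBS26}, at fixed energy in \cite{Osm26}, and at fixed index in \cite{BL26}. These works rely on comparisons between matrices with small independent entries. For a graph of fixed degree, even the smallest modification is a perturbation of norm of order one.

\subsection{Main results}
We prove \eqref{eq:iid} for the bulk eigenvectors of the following model.

\begin{definition}[Random regular graph]
Fix $d\ge3$ and let $N\to\infty$ with $Nd$ even. Let $A$ be the adjacency matrix of a uniformly chosen simple $d$-regular graph on $\{1,\dots,N\}$, with eigenvalues $\lambda_1\le\dots\le\lambda_N$ and any real orthonormal eigenbasis $u_1,\dots,u_N$. The bulk is $(-2\sqrt{d-1},2\sqrt{d-1})$. The Kesten--McKay density and its quantiles are given by
\[
\varrho_d(x)=\frac{d\sqrt{(4(d-1)-x^2)_+}}{2\pi(d^2-x^2)},\qquad N\int_{-\infty}^{\gamma_t}\varrho_d(x)\,\dd x=t .
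\]
\end{definition}

\begin{theorem}\label{theo:poisson}
Fix $p\ge1$ and $\kappa>0$. Let $k_1,\dots,k_p\in[\kappa N,(1-\kappa)N]$ be deterministic indices at mutual distance at least $N^\kappa$. Then the point processes
\[
\sum_{i=1}^N\delta_{Nu_{k_\alpha}(i)^2-b_N},\qquad 1\le\alpha\le p,
\]
converge jointly in distribution, for the vague topology on $(-\infty,\infty]$, to independent Poisson processes of intensity $\frac12\e^{-x/2}\dd x$.

Moreover, fix $x_0\in\R$, $n\ge1$ and $\varepsilon>0$, and let $k=k_1$. With probability tending to one, every vertex $i$ with $Nu_k(i)^2>b_N+x_0$ has a tree as its ball of radius $n$, and
\[
\Big|\frac{u_k(j)}{u_k(i)}-\omega_{\gamma_k}(\dist(i,j))\Big|\le\varepsilon\qquad\text{for all $j$ in this ball.}
\]
\end{theorem}

Looking at the largest atom gives the law of the sup-norm.

\begin{corollary}\label{cor:gumbel}
For every $d\ge3$, $\kappa>0$ and $x\in\R$,
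\[
\max_{\kappa N\le k\le(1-\kappa)N}\Big|\Pb\big(N\|u_k\|_\infty^2-b_N\le x\big)-\e^{-\e^{-x/2}}\Big|\xrightarrow[N\to\infty]{}0 .
\]
\end{corollary}

For an individual bulk eigenvector, this replaces the factor $(\log N)^C$ of \cite{HY24} by $(1+o(1))\sqrt{2\log N}$ and identifies the fluctuations. The bound of \cite{HY24} holds for all eigenvectors at once, and our second theorem gives the sharp form of such a uniform bound in the bulk. Here the short cycles of the graph become visible. For $\ell\ge3$ and $h\ge0$ put
\[
\sv_{\ell,h}(E)=1+2\sum_{n\ge1}\omega_E(2h+n\ell).
\]
This is the local density of states at distance $h$ from an isolated cycle of length $\ell$, divided by $\varrho_d(E)$.

\begin{theorem}\label{theo:uniform}
Let $I$ be a compact interval of positive length in the bulk. Let $\sv(A,I)$ be the supremum of $\sv_{\ell,h}(E)$ over $E\in I$, $h\ge0$ and the lengths $\ell$ of the cycles of the graph. Then, in probability,
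\[
\frac{N}{\log N}\max_{k:\,\lambda_k\in I}\|u_k\|_\infty^2-2\max\{2,\sv(A,I)\}\xrightarrow[N\to\infty]{}0 .
\]
\end{theorem}

The outcome depends on the degree.
\begin{itemize}
\item \textbf{Degree at least five.} The bound in \eqref{eq:omega} gives $\sv_{\ell,h}<2$. The largest entry is then $(2+o(1))\sqrt{\log N/N}$, as for a Haar orthogonal matrix.
\item \textbf{Degrees three and four.} At the upper edge, $\sv_{3,0}$ tends to approximately $3.79$ for $d=3$ and $2.36$ for $d=4$. If $I$ comes close enough to this edge, a single triangle pushes the constant above the Haar value. The limiting constant is then random.
\end{itemize}
We do not treat edge eigenvectors, nor the joint law of eigenvectors whose indices are closer than $N^\kappa$.

\subsection{Sketch of the proof}
A switching picks two random edges $ab$, $a'b'$ and replaces them by $ab'$, $a'b$. It is a reversible rank two perturbation of $A$, used for spectral questions in \cite{BKY17,BHY19,HY24,HHW26}. Our argument has three steps.

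The first step shows that the values of eigenvectors on a random edge are Gaussian up to an error $N^{-c}$ in Wasserstein distance. We use the entropy inequality and the heat flow comparison of \cite{BS19}. The polynomial form of the entropy inequality, with noise of covariance $\Im (A-z)^{-1}$, is due to \cite{HHW26}, where it yields the fourth moment estimate. To get a rate for the whole law we prove a stability statement by stochastic localization \cite{Eld13}, a strategy used for the entropy power inequality in \cite{EM20}.

The second step passes to quadratic forms, which govern the effect of a switching on the resolvent. The two vectors spanning the perturbation are differences of two \emph{independent} samples. Over finite fields, the sum of two independent samples that fool linear tests also fools quadratic tests \cite{BV10,Vio09}. We prove a real version, treating large and small eigenvalues of the form separately as in \cite{DKN10}. The switching vectors can then be handled as Gaussian, both given the old graph and given the new one.

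The third step compares these two descriptions. We integrate by parts in the direction $\Re(A-E-\ii\eta_0)^{-1}q$, where $q$ is a test vector and $\eta_0$ is much larger than the level spacing. This direction sees only the interaction with distant eigenvalues. Given the old graph we obtain the derivative term of Stein's equation for the eigenvector entry, and given the new graph we obtain the drift term. For the Dyson flow, the Ornstein--Uhlenbeck character of the long-range interaction was shown in \cite{BL26}. We use a device of that paper: test functions whose derivatives are dominated by a common envelope give relative errors, and hence factorial moments. In our setting the errors of the first two steps are far larger than $1/N$. We make them relative by retaining only the switchings for which the eigenvector is almost orthogonal to the perturbation, so that none of its entries moves appreciably.

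Section \ref{sec:switch} carries out these steps for a regularized eigenvector. Section \ref{sec:proofs} removes the regularization and proves the theorems. The entropy estimate is proved in Appendix \ref{app:entropy}.

\section{Analysis of a random switching}\label{sec:switch}

We fix a compact interval $\mathbb I$ in the bulk. All energies below lie in a fixed compact subset of its interior. Put
\[
K=\exp\big((\log N)^{1/4}\big).
\]
We write $X\prec Y$, or $X=O_\prec(Y)$, if $|X|\le K^CY$ for a constant $C$. A quantity is \emph{negligible} if it is $O(K^{-D})$ for every $D$. The exponent $D$ is always arbitrary, $N$ is large, and $\scp{\cdot}{\cdot}$ is bilinear.

Let $G(z)=(A-z)^{-1}$. For $\Im z>0$ let $\zeta(z)$ be the root of $(d-1)\zeta^2-z\zeta+1=0$ with $|\zeta|<(d-1)^{-1/2}$, extended by continuity to the bulk. The Stieltjes transform of $\varrho_d$ is $m=\zeta/(\zeta^2-1)$. The Green function of the tree at distance $n$ is $m\zeta^n$, and $\Im(m\zeta^n)(E)=\omega_E(n)\Im m(E)$.

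Fix a small $\mathfrak c>0$ and let $R=\lfloor\frac{\mathfrak c}4\log_{d-1}N\rfloor$. A cycle is \emph{short} if its length is at most $2R+1$. Let $\Omega$ be the set of graphs that have at most $(d-1)^\ell\log^2N$ short cycles of each length $\ell$, and in which distinct short cycles are at distance more than $2R$. Define
\[
P_{ij}(z)=m(z)\sum_{\mathsf w}\zeta(z)^{|\mathsf w|},\qquad \mathsf c_{ij}(E)=\frac{\Im P_{ij}(E)}{\Im m(E)}=\sum_{\mathsf w}\omega_E(|\mathsf w|),
\]
where $\mathsf w$ runs over the non-backtracking walks from $i$ to $j$ of length at most $R$. On $\Omega$ every ball of radius $R$ has at most one cycle, so there are at most two such walks of each length.

We call $i$ \emph{regular} if the only such walk from $i$ to itself is the trivial one. Otherwise $i$ is at some distance $h$ from a cycle of length $\ell$, with $2h+\ell\le R$, and we say that it has \emph{type} $(\ell,h)$. The following facts on $\Omega$ come directly from the definitions and \eqref{eq:omega}.
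\begin{itemize}
\item[(a)] At most $N^{1/2}$ vertices are not regular. At most $C_{\ell,h}\log^2N$ have type $(\ell,h)$, and for these $\mathsf c_{ii}-\sv_{\ell,h}$ is negligible.
\item[(b)] If $\dist(i,j)>\sqrt{\log N}$, then $\mathsf c_{ij}$ is negligible.
\item[(c)] If $i$ is regular and $n=\dist(i,j)\le\sqrt{\log N}$, then $\mathsf c_{ij}(E)-\omega_E(n)$ and $\mathsf c_{jj}-1$ are negligible.
\end{itemize}

Let $\xi\sim\mathrm N(0,N^{-1}\mathrm{Id})$ be independent of $A$ and its eigenbasis, and put $\xi_j=\scp{u_j}{\xi}$. A \emph{random star} is a uniform vertex $o_0$ together with its neighbors $o_1,\dots,o_d$ in uniform order. For a labelling $y$ of the vertices, let $\nu_y$ and $\nu_y^e$ be the laws of $(y_{o_0},\dots,y_{o_d})$ and $(y_{o_0},y_{o_1})$. Shannon entropy is denoted by $\mathbf H$.

\begin{definition}
The good event $\Gd$ is the set of $(A,\xi)$ with $A\in\Omega$ and the following properties.
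\begin{itemize}
\item[\rm(G1)] For all $i,j$, all $\Re z\in\mathbb I$ and $K^{1/2}/N\le\Im z\le1$,
\[
|G_{ij}(z)-P_{ij}(z)|+|(G(z)\xi)(i)|\le(N\Im z)^{-1/4}+N^{-\mathfrak b}.
\]
\item[\rm(G2)] $|\lambda_j-\gamma_j|\le N^{-\mathfrak b}$ for $j<N$. For all $j$, $\sqrt N\|u_j\|_\infty\le(\log N)^{C_0}$ and $\sqrt N|\xi_j|\le\log N$.
\item[\rm(G3)] Every interval $I'\subset\mathbb I$ of length $K/N$ contains between $K/C_0$ and $C_0K$ eigenvalues, and $\sum_{\lambda_j\in I'}\xi_j^2\ge1/N$.
\item[\rm(G4)] Let $Q=\lfloor N^{1/(2d+2)}\rfloor$. For every $\nu$, the number of $y\in\{1,\dots,Q\}^N$ with $\nu_y=\nu$ is at most $\exp\big(N\mathbf H(\nu)-\frac{Nd}2\mathbf H(\nu^e)+N^{2/3}\big)$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:good}
For suitable $\mathfrak b\in(0,\frac15)$ and $C_0$, we have $\Pb(\Omega)\to1$ and $\Pb(\Omega\setminus\Gd)\le N^{-D}$.
\end{lemma}

\begin{proof}
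We use the configuration model, which is simple with probability bounded below. The expected number of short cycles of length $\ell$ is $O((d-1)^\ell)$. The expected number of minimal connected subgraphs with two cycles and at most $6R+2$ edges is $O(R^3(d-1)^{6R}/N)$. Hence $\Pb(\Omega)\to1$.

Let $\bar\Omega$ be the set of graphs in which every ball of radius $R$ has at most one cycle, and at most $N^{\mathfrak c}$ of these balls have a cycle. It contains $\Omega$. By \cite[Theorems 1.2, 1.4 and 4.2]{HY24}, the last one in the form given in \cite[Section 3.3]{HY26}, the following holds with probability $1-O(N^{-D})$ given $\bar\Omega$. The bounds on $\lambda_j$ and $u_j$ in (G2) are valid. Furthermore, for some $c>0$, all $\Re z\in\mathbb I$ and $C(\log N)^{300}/N\le\Im z\le1$, the entry $G_{ij}(z)$ is within
\[
C(\log N)^{100}\big(N^{-c}+(N\Im z)^{-1/2}\big)
\]
of the corresponding entry for the neighborhood of radius $R/100$ of $\{i,j\}$, completed to an infinite $d$-regular graph by attaching trees. Lifting to the universal cover shows that this entry is $m\sum\zeta^{|\mathsf w|}$, summed over all non-backtracking walks from $i$ to $j$ in the completed graph. It therefore differs from $P_{ij}$ by $O((d-1)^{-R/200})$. This proves the first half of (G1).

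In particular $\Im\Tr G(z)\asymp N$ for $\Re z$ near $\mathbb I$ and $K^{1/2}/N\le\Im z\le1$, which gives the eigenvalue count in (G3). The bounds involving $\xi$ follow from Gaussian and chi-square tails and a net in $z$, because $\E_\xi|(G\xi)(i)|^2=\Im G_{ii}/(N\Im z)$.

For (G4), order the half-edges at each vertex. There are $\e^{O(\sqrt N\log N)}$ possible empirical laws $\nu'$ of the labels of the ordered stars. If $\nu'$ symmetrizes to $\nu$, there are at most $\e^{N\mathbf H(\nu')}\le\e^{N\mathbf H(\nu)}$ ways to assign labelled stars with this empirical law to the vertices. An assignment marks $n_{ss'}=Nd\,\nu^e(s,s')$ half-edges with the pair $(s,s')$. The random matching respects these marks with probability
\[
\frac{\prod_{s<s'}n_{ss'}!\,\prod_s(n_{ss}-1)!!}{(Nd-1)!!}=\exp\Big(-\frac{Nd}2\mathbf H(\nu^e)+O(Q^2\log N)\Big),
\]
or zero. Markov's inequality and a union bound over $\nu$ finish the proof.
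\end{proof}

On $\Gd$, property (G3) gives, for $L\ge K$,
\begin{equation}\label{eq:sums}
\sum_j\frac1{1+N|\lambda_j-E|}\le CK,\qquad\sum_{j:\,N|\lambda_j-E|>L}\frac1{N^2|\lambda_j-E|^2}\le\frac CL .
\end{equation}
We call a vector $v$ \emph{flat} if $\scp{u_j}v\prec N^{-1/2}$ for all $j$, and \emph{concentrated at $E$} if $\scp{u_j}v\prec\sqrt N/(1+N|\lambda_j-E|)$ for all $j$. We say that $z$ is \emph{near $E$} if $z-E\prec1/N$ and $0<1/\Im z\prec N$. The coordinate vectors $e_i$ and $\xi$ are flat. For $z$ near $E$, $G(z)$ maps flat vectors to concentrated ones. A concentrated vector divided by $N$ is flat, and its pairing with a flat vector is $O_\prec(1)$ by \eqref{eq:sums}.

We regularize eigenvectors by a resolvent below the level spacing and a smoothed counting function, in the spirit of \cite{KY13}. Let $\eta=K^{-14}/N$, $\eta'=K^{-11}/N$ and
\[
\psi(E)=G(E+\ii\eta)\xi,\qquad x(E)=\frac{\sqrt N\Im\psi(E)}{\|\Im\psi(E)\|},\qquad
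\Nc(E)=\sum_j\Big(\frac12+\frac1\pi\arctan\frac{E-\lambda_j}\eta\Big).
\]
Let $x'(E)$ be the component of $\Re\psi$ orthogonal to $x$, rescaled to have norm $\sqrt N$. Let $N\Sigma(E)$ be the Gram matrix of $(\Re\psi,\Im\psi)$. On $\Gd$,
\begin{equation}\label{eq:nondeg}
\|\Sigma\|+\|\Sigma^{-1}\|+\Nc'/N+N/\Nc'\prec1 .
\end{equation}
The upper bounds follow from \eqref{eq:sums} and the lower bounds from (G3). For $\Sigma^{-1}$, note that if $s_1^2+s_2^2=1$, then $|s_1(\lambda-E)+s_2\eta|\ge\eta$ on one of the two intervals $E\pm[K/N,2K/N]$.

Fix a smooth probability density $\theta$ supported in $[-\frac14,\frac14]$. Fix also a smooth $\chi_0:\R\to[0,1]$ that equals $1$ on $(-\infty,\frac54]$ and $0$ on $[\frac32,\infty)$. Define
\[
\Theta_t(E)=\theta(\Nc(E)-t)\,\Nc'(E),\qquad
\chi(E)=\chi_0\big(\eta'\Im\Tr G(E+\ii\eta')\big)\Big(1-\chi_0\big(K^2N\|\eta\Im\psi(E)\|^2\big)\Big).
\]
The function $\Theta_t$ is a probability density in $E$. We will see in Lemma \ref{lem:regularization} that $\Theta_{k-1/2}$ selects the $k$-th eigenvector, and that $\chi(E)>0$ certifies that $x(E)$ is close to an eigenvector.

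Fix $p,r\ge1$ and $\kappa>0$. Let $\mathbf t=(t_1,\dots,t_p)$ consist of real numbers in $[\kappa N,(1-\kappa)N]$ at mutual distance at least $N^\kappa$. Given $(A,\xi)$, sample independent energies $E_\alpha$ with densities $\Theta_{t_\alpha}$. Let $\mathsf V$ be a deterministic set of $O(1)$ vertices, let $q_1,\dots,q_r$ be bounded deterministic real vectors supported on $\mathsf V$, and let $\alpha_1,\dots,\alpha_r\le p$. Put
\[
X_l=\scp{q_l}{x(E_{\alpha_l})},\qquad \sC_{ll'}=\one_{\alpha_l=\alpha_{l'}}\scp{q_l}{\mathsf c(\gamma_{t_{\alpha_l}})q_{l'}} .
\]
Let $\Ec$ be an event determined by the neighborhood of radius $R$ of $\mathsf V$, and write $\Et[Y]=\E[\one_{\Gd\cap\Ec}Y]$. Finally, $\chi$ stands either for $1$ or for $\prod_\alpha\chi(E_\alpha)$. The main result of this section is a Stein identity with relative error.

\begin{theorem}\label{theo:stein}
Let $F:\R^r\to[0,N^C]$ satisfy $F(X')\le2F(X)$ whenever $|X-X'|\le1/K$. Let $f$ be a $C^2$ function with $|f|+|\nabla f|+|\nabla^2f|\prec F$. Then for every $l\le r$ and $D>0$, uniformly in the above data,
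\[
\bigg|\Et\bigg[\chi\Big(\sum_{l'}\sC_{ll'}\partial_{l'}f(X)-X_lf(X)\Big)\bigg]\bigg|
\le K^{-D}\sup_{|\mathbf t'-\mathbf t|_\infty\le3}\mathbf E_{\mathbf t'}[F(X)]+N^{-D}.
\]
\end{theorem}

\subsection{Eigenvectors on a random edge}
In this subsection a point of $\Gd$ is fixed.

\begin{proposition}\label{prop:edge}
For every $n\ge1$ there is $c>0$ with the following property. Let $\phi^1,\dots,\phi^n$ be orthogonal vectors of norm $\sqrt N$, where $\phi^\alpha$ is a combination of the $u_j$ with $|\lambda_j-E_\alpha|\le N^{-1+c}$. The energies $E_\alpha$ may coincide. If $(a,b)$ is a uniform directed edge, then $(\phi^\alpha(a),\phi^\alpha(b))_{\alpha\le n}$ is within $W_2$-distance $N^{-c}$ of $n$ independent Gaussian pairs with mean zero, unit variances and correlations $E_\alpha/d$.
\end{proposition}

Let $\sigma=N^{-c_1}$, $B=\sigma^{-c_2}$ and $c=c_1c_2/4$, with $c_1,c_2>0$ small. By (G2) and (G3),
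\begin{equation}\label{eq:phi}
\|\phi^\alpha\|_\infty\le B,\qquad\|(A-E_\alpha)\phi^\alpha\|_\infty\le\sigma B .
\end{equation}
We make the following construction for each $\alpha$, omitting this index when possible. Let $\sC_\star$ be the matrix $\Im(m\zeta^{\dist})/\Im m$ at $z=E+\ii\sigma$, indexed by a vertex of the tree and its neighbors. Choose unit vectors $\mathbf e_0,\dots,\mathbf e_d\in\R^{d+1}$ with Gram matrix $\sC_\star$. For $i\ge1$ write $\mathbf e_i=\rho\,\mathbf e_0+\sqrt{1-\rho^2}\,\mathbf n_i$, where $\mathbf n_i\perp\mathbf e_0$ is a unit vector, and put $\mathbf n_*=\sum_i\mathbf n_i$. The spectral theorem on the tree gives $\rho=E/d+O(\sigma)$ and $|\sum_{i\ge1}\mathbf e_i-E\mathbf e_0|^2=\sigma/\Im m-\sigma^2$. Hence
\begin{equation}\label{eq:simplex}
|\mathbf n_*|^2=\frac{\sigma(1+O(\sigma))}{(1-\rho^2)\Im m},\qquad\scp{\mathbf n_i}{\mathbf n_j}=-\frac1{d-1}+O(\sigma)\quad(i\ne j).
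\end{equation}

Define the random vector $\mathbf X\in\bigoplus_\alpha\R^{d+1}$ by $\scp{\mathbf X}{\mathbf e_i^\alpha}=\phi^\alpha(o_i)$, where $(o_i)$ is a random star. By \eqref{eq:phi} and \eqref{eq:simplex},
\begin{equation}\label{eq:signal}
|\scp{\mathbf X}{\mathbf n_*^\alpha}|\le C\sigma B,\qquad|\mathbf X|\le CB .
\end{equation}
Let $\sP_i$ be the orthogonal projection onto the span of all $\mathbf e_0^\alpha,\mathbf e_i^\alpha$. Let $\mathsf R$ be the reflection of the range of $\sP_1$ that exchanges $\mathbf e_0^\alpha$ and $\mathbf e_1^\alpha$. The law of $\mathbf X$ is invariant under permutations of the neighbors, and the law of $\sP_1\mathbf X$ is invariant under $\mathsf R$. Let $O_s=s\mathbf X+\mathbf B_s$, with $\mathbf B$ an independent Brownian motion, and write $\mathrm I$ for mutual information. The next lemma is proved in Appendix \ref{app:entropy}.

\begin{lemma}\label{lem:deficit}
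If $c_1$ is small enough and $c_2\le\frac12$, then $\frac d2\,\mathrm I(\mathbf X;\sP_1O_B)-\mathrm I(\mathbf X;O_B)\le C\sigma$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:edge}]
Let $\sk_1,\sk_2,\sk_3$ be the first three cumulant tensors of $\mathbf X$ given $O_s$. Let $\sk_1^e,\sk_2^e,\sk_3^e$ be those of $\sP_1\mathbf X$ given $\sP_1O_s$. All are bounded by $B^C$. They satisfy the filtering equations \cite{Eld13}
\begin{equation}\label{eq:filter}
\dd\sk_1=\sk_2\,\dd\beta,\qquad\dd\sk_2=\sk_3\,\dd\beta-\sk_2^2\,\dd s,
\end{equation}
where $\dd\beta=\dd O-\sk_1\dd s$ is a Brownian motion. The same equations hold with superscripts $e$, where $\dd\beta^e=\sP_1\dd\beta+(\sP_1\sk_1-\sk_1^e)\dd s$ is a Brownian motion in the filtration of $\sP_1O$. For a process $Z$ we write $Z\approx0$ if $\int_0^B\E|Z_s|^2\dd s\le B^C\sigma^{1/C}$, with $C$ independent of $c_2$.

\emph{The means agree.} With $v_0=\scp v{\mathbf e_0}$ and $v_i=\scp v{\mathbf n_i}$, consider the quadratic forms
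\[
\mathsf Q_i(v)=\sum_\alpha\Big(\frac1dv_0^2+\frac{d-1}dv_i^2+\frac{(d-2)\rho}{d\sqrt{1-\rho^2}}\,v_0v_i\Big).
\]
If $v$ satisfies \eqref{eq:signal}, then \eqref{eq:simplex} gives $\sum_i\mathsf Q_i(v)=|v|^2+O(\sigma B^2)$. In the basis $(\mathbf e_0,\mathbf n_1)$, each block of $\mathsf Q_1$ has trace one, and its traceless part anticommutes with $\mathsf R$. Thus $\mathsf Q_1(v)+\mathsf Q_1(\mathsf Rv)=|v|^2$ on the range of $\sP_1$. Each block has determinant
\[
\frac{4(d-1)-d^2\rho^2}{4d^2(1-\rho^2)},
\]
which is bounded below because $E$ is in the bulk. The two symmetries and the orthogonality of conditional expectations give
\[
\frac d2\,\E|\sP_1\mathbf X-\sk_1^e|^2-\E|\mathbf X-\sk_1|^2
=d\,\E\,\mathsf Q_1(\sP_1\sk_1-\sk_1^e)+O(\sigma B^2).
\]
By Duncan's formula \cite{Dun70}, $\mathrm I(\mathbf X;O_B)=\frac12\int_0^B\E|\mathbf X-\sk_1|^2\dd s$, and likewise for $\sP_1O_B$. Lemma \ref{lem:deficit} therefore implies $\sP_1\sk_1-\sk_1^e\approx0$.

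\emph{The higher cumulants agree.} Suppose that $\dd Z=\mu\,\dd s+\mathsf S\,\dd\beta$, with $Z,\mu,\mathsf S$ bounded by $B^C$, and that $\int_0^B\E|Z|^2\le\epsilon\le1$. It\^o's formula gives
\[
\int_0^s\E|\mathsf S|^2\le\E|Z_s|^2+B^C\sqrt\epsilon .
\]
Averaging over $s\in[B-\sqrt\epsilon,B]$, and bounding $\mathsf S$ trivially on that interval, yields $\int_0^B\E|\mathsf S|^2\le B^C\sqrt\epsilon$. So $Z\approx0$ implies $\mathsf S\approx0$. Applying this twice with \eqref{eq:filter}, we get first $\sP_1\sk_2-\sk_2^e\approx0$ and then
\begin{equation}\label{eq:k3}
\sk_3(\sP_1\cdot,\cdot,\cdot)-\sk_3^e\approx0 .
\end{equation}

\emph{The third cumulant vanishes.} Since $\sk_3^e$ is symmetric, \eqref{eq:k3} allows us to move $\sP_1$ between the arguments of $\sk_3$. By permutation symmetry the same holds for $\sP_2$. Thus, for all unit vectors $v,v',v''$,
\[
\sk_3(\sP_1\sP_2v,v',v'')\approx\sk_3(v,\sP_1v',\sP_2v'')\approx\sk_3(\sP_2\sP_1v,v',v'').
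\]
In each block, $\sP_1\sP_2-\sP_2\sP_1=\scp{\mathbf n_1}{\mathbf n_2}(\mathbf n_1\mathbf n_2^\top-\mathbf n_2\mathbf n_1^\top)$. By \eqref{eq:simplex} and $d\ge3$, this has a bounded inverse on the span of $\mathbf n_1,\mathbf n_2$. It follows that $\sk_3(\mathbf n_1^\alpha,\cdot,\cdot)\approx0$, and then $\sk_3^e(\mathbf n_1^\alpha,\cdot,\cdot)\approx0$ by \eqref{eq:k3}. By reflection symmetry the latter also holds for $\mathsf R\mathbf n_1=\sqrt{1-\rho^2}\,\mathbf e_0-\rho\,\mathbf n_1$. These vectors span the range of $\sP_1$, so $\sk_3^e\approx0$.

\emph{Conclusion.} The $\phi^\alpha$ are orthogonal to the constants and to each other. Hence $\sP_1\mathbf X$ is centered, with covariance $\mathrm{Id}+O(\sigma)$ on the range of $\sP_1$. The matrix $\mathsf D_s=\sk_2^e-(1+s)^{-1}\mathrm{Id}$ has drift $-(\sk_2^e+(1+s)^{-1})\mathsf D_s$, which can only decrease its Hilbert--Schmidt norm. Thus $\E|\mathsf D_s|^2\le|\mathsf D_0|^2+\int_0^s\E|\sk_3^e|^2$, and $\mathsf D\approx0$. So at time $B$ the vector $\sk_1^e$ is within $B^C\sigma^{1/C}$ in $L^2$ of $\int_0^B(1+s)^{-1}\dd\beta^e$, a Gaussian vector of covariance $\frac B{1+B}\mathrm{Id}$. Finally,
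\[
\E|\sP_1\mathbf X-\sk_1^e(B)|^2\le\E|\sP_1\mathbf X-\sP_1O_B/B|^2\le C/B .
\]
For small $c_2$ the total error in $W_2$ is $O(B^{-1/2})=O(N^{-2c})$.
\end{proof}

\subsection{Quadratic observables of two random edges}
We begin with the passage from linear to quadratic phases.

\begin{lemma}\label{lem:quadratic}
Let $V$ be a random vector in $\R^n$ with $n\prec1$ and $|V|\prec1$. Suppose that $|\E\e^{\ii\scp sV}-\e^{-|s|^2/2}|\le N^{-c}|s|$ for all $s\in\R^n$. Let $U=(V-V')/\sqrt2$, where $V'$ is an independent copy, and let $Z$ be standard Gaussian. Then $\E\e^{\ii\mathsf q(U)}-\E\e^{\ii\mathsf q(Z)}$ is negligible, uniformly over real polynomials $\mathsf q$ of degree at most two with coefficients $O_\prec(1)$.
\end{lemma}

\begin{proof}
Let $\Lambda=K^C$ bound $n$, $|V|$, $|U|$ and the norms of the linear and quadratic parts of $\mathsf q$. After a rotation the quadratic part is $\sum_j\mu_jU_j^2$. Let $k$ be an even integer closest to $\sqrt{\log N}$. Then $\Lambda^{Ck}=N^{o(1)}$, and $\e^{-c'k}$ is negligible for each $c'>0$. Let $c_0$ be a small absolute constant.

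Suppose first that $\sum_j\min(\mu_j^2,c_0^2)\ge c_0^2k$. The phase is $-\sum_j\mu_jV_jV_j'$ plus a function of $V$ plus a function of $V'$. Applying the Cauchy--Schwarz inequality twice, with independent copies $V^1,\dots,V^4$, gives
\[
|\E\e^{\ii\mathsf q(U)}|^4\le\E\exp\Big(\ii\sum_j\mu_j(V^1_j-V^2_j)(V^3_j-V^4_j)\Big)=\prod_j(1+4\mu_j^2)^{-1/2}+O(\Lambda^2N^{-c}).
\]
In the last step we replaced the four vectors by Gaussians one at a time, the phase being affine in each. The product is at most $\e^{-c_0^2k/2}$. The same bound holds for $Z$, so both expectations are negligible.

Now suppose that $\sum_j\min(\mu_j^2,c_0^2)<c_0^2k$. The difference $g(s)$ of the characteristic functions of $U$ and $Z$ is $O(N^{-c}|s|)$ for real $s$, and $O(1)$ for $|\Im s|\le1/\Lambda$. Apply the three lines theorem to $\lambda\mapsto\e^{-\lambda^2}g(s+\lambda s')$ on $0\le\Im\lambda\le1$, with $s,s'$ real and $|s'|\le1/\Lambda$. This gives $|g(s)|\le CN^{-c/2}(1+|s|)$ for $|\Im s|\le1/(2\Lambda)$. By Cauchy's estimates, for every multi-index $|\mathbf a|\le2k$ and every real $s$,
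\begin{equation}\label{eq:mixed}
\big|\E\,U^{\mathbf a}\e^{\ii\scp sU}-\E\,Z^{\mathbf a}\e^{\ii\scp sZ}\big|\le N^{-c/2+o(1)}(1+|s|).
\end{equation}
At most $k$ indices have $|\mu_j|\ge c_0$. For each of them, multiply $\e^{\ii\mu_jU_j^2}$ by $\chi_0(U_j^2/\Lambda^2)$. This changes nothing for $U$, and has a negligible effect for $Z$. The modified factor is a Fourier integral against a measure whose total variation, weighted by $1+|s_j|$, is at most $\Lambda^C$.

Let $\mathsf q_0(U)=\sum_{|\mu_j|<c_0}\mu_j(U_j^2-1)$. Replace $\e^{\ii\mathsf q_0}$ by its Taylor polynomial of degree $k-1$, at a cost of at most $\mathsf q_0^k/k!$. Bernstein's inequality gives $\|\mathsf q_0(Z)\|_{L^k}\le Cc_0k$, so $\E\,\mathsf q_0(Z)^k/k!\le2^{-k}$ for small $c_0$. By \eqref{eq:mixed}, the remainder for $U$ is negligible as well. What is left is a superposition of the functions in \eqref{eq:mixed} with total weight $\Lambda^{Ck}=N^{o(1)}$.
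\end{proof}

Let $(a,b)$ and $(a',b')$ be independent uniform directed edges. Define
\[
w_\pm=\frac{(e_a\pm e_b)-(e_{a'}\pm e_{b'})}{\sqrt2},\qquad W=(w_+,w_-),\qquad J=\diag(-1,1),\qquad\wt A=A+WJW^\top .
\]
The matrix $\wt A$ results from replacing $ab,a'b'$ by $ab',a'b$. A tilde always refers to $(\wt A,\xi)$. The vectors $w_\pm$ are flat on $\Gd$, and $\E[w_\pm w_\pm^\top\mid A]\preceq\frac2N(1\pm A/d)$. We set $c_\pm(E)=2(1\pm E/d)$.

Call the switching \emph{separated} if, once the two edges are deleted, their four endpoints are at distance more than $2R$ from each other, from $\mathsf V$, and from all short cycles. Given $A\in\Omega$, this fails with probability at most $N^{-1/2}$. A separated switching does not change the neighborhood of radius $R$ of $\mathsf V$, nor membership in $\Omega$. On separated configurations, the map
\[
\big(A,(a,b),(a',b')\big)\longmapsto\big(\wt A,(a,b'),(a',b)\big)
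\]
is a measure preserving involution that exchanges $w_+$ and $w_-$. It preserves the event
\[
\Bc=\{\text{the switching is separated},\ (A,\xi)\in\Gd,\ (\wt A,\xi)\in\Gd\}.
\]
By the involution and Lemma \ref{lem:good}, every function $0\le Y\le N^C$ of $(A,\xi)$ satisfies
\begin{equation}\label{eq:Bc}
\E[\one_{\Gd\setminus\Bc}Y]\le N^{-1/2}\,\E[\one_\Gd Y]+N^{-D}.
\end{equation}
Let $\Gamma(z)=W^\top G(z)W$. For a separated switching of a point of $\Gd$, and $K\le L\prec1$, (G1) gives
\begin{equation}\label{eq:tree}
\Gamma(E+\ii L/N)=\Gamma_0(E)+O(L^{-1/4}),\qquad\Gamma_0=2m\diag(1+\zeta,1-\zeta),\qquad\Im\Gamma_0=\Im m\,\diag(c_+,c_-).
\end{equation}

Now fix a point of $\Gd$ and energies $E_1,\dots,E_p$ at mutual distance at least $N^{-1+\kappa/2}$. An \emph{observable} is the real or imaginary part of one of the following functions of $W$:
\begin{itemize}
\item $\scp v{w_\pm}$, with $v$ concentrated at some $E_\alpha$;
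\item an entry of $\Gamma(z)$ or of $W^\top G(z)^2W/N$, with $z$ near some $E_\alpha$.
\end{itemize}
Observables are $O_\prec(1)$ for every choice of the two edges.

Let $L=K^{D_1}$ with $D_1$ large. Let $\Pi_\alpha$ be the spectral projection onto $|\lambda_j-E_\alpha|\le L^2/N$, and put $z_\alpha^*=E_\alpha+\ii L/N$. The \emph{truncation} $Y^\circ$ of an observable $Y$ is obtained by replacing $v$, $G(z)^2$ and $\Gamma(z)$ respectively by
\[
\Pi_\alpha v,\qquad\Pi_\alpha G(z)^2,\qquad\Gamma^\circ(z)=\Gamma_0(E_\alpha)+W^\top\Pi_\alpha\big(G(z)-G(z^*_\alpha)\big)W .
\]
Let $W^{\rm g}$ have independent coordinates $\scp{u_j}{w^{\rm g}_\pm}\sim\mathrm N(0,c_\pm(E_\alpha)/N)$ for $u_j$ in the range of $\Pi_\alpha$, and no other components.

\begin{proposition}\label{prop:replace}
Let $Y$ be a list of $O(1)$ observables. Expectations are over the two edges or over $W^{\rm g}$.
\begin{itemize}
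\item[\rm(i)] If $|\Phi(y)|+|\nabla\Phi(y)|\prec(1+|y|)^C$, then $\E\Phi(Y(W))-\E\Phi(Y^\circ(W^{\rm g}))\prec L^{-1/4}$, with an implicit exponent independent of $D_1$.
\item[\rm(ii)] Let $\|\Phi\|_{C^2}\prec1$ and let $Nv$ be concentrated at $E_\alpha$. Write $\partial_v^\pm$ for the derivative in $w_\pm$ in the direction $v$. Then
\[
\E\big[N\scp v{w_\pm}\Phi(Y)\big]-c_\pm(E_\alpha)\,\E\big[\partial_v^\pm\Phi(Y)\big]\quad\text{is negligible.}
\]
\end{itemize}
\end{proposition}

\begin{proof}
The covariance bound on $w_\pm$, together with \eqref{eq:sums} and \eqref{eq:tree}, gives $\E|Y(W)-Y^\circ(W)|\prec L^{-1/4}$. For instance, $(1-\Pi_\alpha)(G(z)-G(z_\alpha^*))$ has trace norm $O(N/L)$. Both $Y(W)$ and $Y^\circ(W)$ are $O_\prec(1)$ with an exponent independent of $D_1$, so we may replace the first by the second.

For $u_j$ in the range of $\Pi_\alpha$, put $V_{j,\pm}=\sqrt{N/c_\pm(E_\alpha)}\,(u_j(a)\pm u_j(b))$. Every linear functional of $V$ has the form $\sum_\alpha(\phi_\alpha(a)+\phi_\alpha'(b))$ with $\phi_\alpha,\phi'_\alpha$ in the range of $\Pi_\alpha$. Proposition \ref{prop:edge} with $n=2p$ thus shows that $V$ satisfies the hypothesis of Lemma \ref{lem:quadratic}. The components of $Y^\circ(W)$ are polynomials of degree at most two in the corresponding vector $U$. So the characteristic functions of $Y^\circ(W)$ and $Y^\circ(W^{\rm g})$ differ negligibly at all frequencies $O_\prec(1)$. Cutting $\Phi$ off at a radius $K^C$, mollifying it at scale $1/L$, and applying Fourier inversion proves (i).

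The components of $\partial_v^\pm Y$ are constants and linear observables, so (i) applies to the expression in (ii). For $W^{\rm g}$ we use exact Gaussian integration by parts in the direction $\Pi_\alpha v$. We have $\|(1-\Pi_\alpha)v\|\prec N^{-1/2}/L$ and $\|G(z^*_\beta)\|\le N/L$ for all $\beta$. Hence $\partial^\pm_{\Pi_\alpha v}Y^\circ$ and $(\partial_v^\pm Y)^\circ$ differ by $O_\prec(1/L)$ in $L^2$. The expression in (ii) is therefore $O_\prec(L^{-1/4})$, and $D_1$ is arbitrary.
\end{proof}

\subsection{Comparison of the old and the new graph}
We now evaluate a single expectation in two ways.

\begin{proof}[Proof of Theorem \ref{theo:stein}]
We may assume that $\alpha_l=1$, and we write $q=q_l$. We first freeze the energies. Set
\[
\Xi=\chi\prod_\alpha\frac{\Theta_{t_\alpha}(E_\alpha)}N,\qquad\mathsf F=F(X)\prod_\alpha\one_{|\Nc(E_\alpha)-t_\alpha|\le2}.
\]
It is enough to prove, for deterministic $E_1,\dots,E_p$, that
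\begin{equation}\label{eq:frozen}
\bigg|\E\bigg[\one_{\Gd\cap\Ec}\,\Xi\Big(\sum_{l'}\sC_{ll'}\partial_{l'}f(X)-X_lf(X)\Big)\bigg]\bigg|\le K^{-D}\,\E[\one_{\Gd\cap\Ec}\mathsf F]+N^{-D}.
\end{equation}
Indeed, \eqref{eq:nondeg} gives $N\one_{|\Nc(E)-t|\le2}\prec\int_{t-3}^{t+3}\Theta_{t'}(E)\dd t'$, so the theorem follows on multiplying \eqref{eq:frozen} by $N^p$ and integrating. We may assume that $\Xi$ does not vanish identically on $\Gd$. By (G2), \eqref{eq:sums} and \eqref{eq:nondeg}, this forces $|E_\alpha-\gamma_{t_\alpha}|\le CN^{-\mathfrak b}$, and the energies are at mutual distance at least $N^{-1+\kappa/2}$.

We choose a small power $\delta$ of $1/K$ in Step 1, and a large power $M$ of $K$ at the end. In this proof the exponents implicit in $\prec$ do not depend on $M$. The exponents in the hypotheses of Proposition \ref{prop:replace} may depend on $M$, which is harmless because its errors can be made negligible. Let
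\[
\eta_0=M/N,\qquad z_0=E_1+\ii\eta_0,\qquad v=\eta_0\Re G(z_0)q,\qquad c_\pm=c_\pm(E_1).
\]
Let $S$ be the list of the $4p$ numbers $\scp{w_\pm}{\wt x(E_\alpha)}$ and $\scp{w_\pm}{\wt x'(E_\alpha)}$. Two of them are $s=\scp{w_+}{\wt x(E_1)}$ and $s'=\scp{w_+}{\wt x'(E_1)}$. Define
\[
\varpi(S)=s\,\chi_0(|S|^2/\delta^2),\qquad\Fc=\wt\Xi\,\varpi(S)f(\wt X),\qquad
\mathcal I=\E\big[\one_{\Bc\cap\Ec}\,N\scp v{w_+}\Fc\big].
\]
We write $\mathrm{Err}$ for any quantity that is $O_\prec(M^{-1/4})\,\E[\one_{\Gd\cap\Ec}\mathsf F]+O(N^{-D})$.

\emph{Step 1: integration by parts given $A$.} For $z=E_\alpha+\ii\eta$, the resolvent identity gives
\begin{equation}\label{eq:woodbury}
\begin{gathered}
\wt G=G-GW(J+\Gamma)^{-1}W^\top G,\qquad\wt\psi=\psi-GWJW^\top\wt\psi,\\
\wt\Nc=\Nc+1-\tfrac1\pi\Im\Tr\log(J+\Gamma).
\end{gathered}
\end{equation}
The first formula also holds at $E_\alpha+\ii\eta'$. On $\Bc$, at all these points, $\Im\Gamma\succeq(N\eta/K)\Im\Gamma(E_\alpha+\ii K/N)\succeq K^{-C}$ by \eqref{eq:tree}. So $(J+\Gamma)^{-1}\prec1$, the principal logarithm is smooth, and $|\wt\Nc-\Nc|\le1$.

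Fix $(A,\xi)\in\Gd$. By \eqref{eq:woodbury} and $\eta G\overline G=\Im G$, the quantities $\wt\Sigma$, $\wt\Nc$, $\wt\Xi$, $S$ and $\wt X$ are explicit functions of $O(1)$ observables $Y$. By \eqref{eq:nondeg} for $\wt A$, their first two derivatives are $O_\prec(1)$ on a $K^{-C}$-neighborhood of the values that $Y$ takes on $\Bc$.

On the support of $\varpi$ we have $W^\top\wt\psi\prec\delta$. Then $\|\wt\psi-\psi\|_\infty\prec\delta$ by \eqref{eq:woodbury}, and so $\wt X-X\prec\delta$. We fix $\delta$ so that $|\wt X-X|\le1/(2K)$ there. After shrinking the neighborhood and multiplying by a smooth cutoff, we obtain a function $\Phi$ such that $\Fc=\Phi(Y)$ near the values taken on $\Bc$, and
\[
\|\Phi\|_{C^2}\prec\mathsf F .
\]
This bound is the reason why the error is relative. Proposition \ref{prop:replace}(ii) and \eqref{eq:Bc} give
\begin{equation}\label{eq:first}
\mathcal I=c_+\,\E[\one_{\Bc\cap\Ec}\,\partial\Fc]+\mathrm{Err},
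\end{equation}
where $\partial=\partial_v^+$ is taken with $A$ fixed. Thus $\partial\wt A=-(vw_+^\top+w_+v^\top)$.

\emph{Step 2: the derivative.} We work on $\Bc$, and flatness now refers to $\wt A$. Let $y=\Im\wt G(z_0)q$. Since $\eta_0\Re\wt G(z_0)=(\wt A-E_1)\Im\wt G(z_0)$, the resolvent identity gives
\[
v=(\wt A-E_1)y+\eta_0\Re\big(\wt G(z_0)WJW^\top G(z_0)q\big),
\]
and $W^\top G(z_0)q=O(M^{-1/4})$ by (G1). We claim that for every flat $v'$ and $z\in\{E_\alpha+\ii\eta,E_\alpha+\ii\eta'\}$,
\begin{equation}\label{eq:key}
\scp{v'}{\wt G(z)v}=\one_{\alpha=1}\scp{v'}y+O_\prec(M^{-1/4}).
\end{equation}
For $\alpha=1$, the vector $v-(\wt A-z)y$ is $M^{-1/4}$ times a flat vector, which proves the claim. For $\alpha\ne1$, we use $\scp{\wt u_j}v\prec N^{-1/2}\eta_0/|\wt\lambda_j-z_0|$. The left side is then $O_\prec(\eta_0/|E_1-E_\alpha|)$, which is negligible.

The main term in \eqref{eq:key} is itself $O_\prec(M^{-1/4})$ in two cases: when $v'\in\{\xi,w_+,w_-\}$, by (G1), and when $Nv'$ is concentrated, by \eqref{eq:sums}. Now
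\[
\partial\wt\psi=\wt Gv\,\scp{w_+}{\wt\psi}+\wt Gw_+\scp\xi{\wt Gv},\qquad
\partial\wt\Nc=\frac2\pi\Im\scp{w_+}{\wt Gv},\qquad
\partial\frac{\Tr\wt G}N=2\Big\langle\frac{\wt Gw_+}N,\wt Gv\Big\rangle,
\]
and $\scp v{\wt\psi}=\scp\xi{\wt Gv}$. Hence $\partial\wt\Sigma$, $\partial\wt\Xi$ and $\partial S$ are $O_\prec(M^{-1/4})$. Also $\scp{q_{l'}}y=\Im m(E_1)\,\sC_{ll'}+O(M^{-1/4})$ when $\alpha_{l'}=1$, by (G1). So for all $l'$,
\[
\partial\wt X_{l'}=s\,\Im m(E_1)\,\sC_{ll'}+O_\prec(M^{-1/4}).
\]
The resulting errors in $\partial\Fc$ are $O_\prec(M^{-1/4}\wt{\mathsf F})$. They contribute $\mathrm{Err}$ to \eqref{eq:first}, by the involution.

Next we condition on $(\wt A,\xi)$. By the involution and \eqref{eq:Bc}, Proposition \ref{prop:replace} applies to $\wt A$ with the roles of $w_+$ and $w_-$ exchanged. By part (i), we may replace $S$ by a vector $S^{\rm g}$ of independent centered Gaussians, in which $s$ and $s'$ have variance $c_-$. For this vector,
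\begin{equation}\label{eq:varkappa}
\varkappa:=\E[s\,\varpi(S^{\rm g})]=c_-\E[\partial_s\varpi(S^{\rm g})]\asymp\delta^{4p+2},\qquad\E[\partial_{s'}\varpi(S^{\rm g})]=0 .
\end{equation}
Renaming $\wt A$ as $A$, we arrive at
\begin{equation}\label{eq:diffusion}
\mathcal I=\varkappa c_+\Im m(E_1)\,\E\Big[\one_{\Gd\cap\Ec}\,\Xi\sum_{l'}\sC_{ll'}\partial_{l'}f(X)\Big]+\mathrm{Err}.
\end{equation}

\emph{Step 3: integration by parts given $\wt A$.} Let $\wt v=\eta_0\wt G(z_0)q$ and $\wt\Gamma=W^\top\wt G(z_0)W$. The resolvent identity gives $W^\top G(z_0)=(1-\wt\Gamma J)^{-1}W^\top\wt G(z_0)$ and $(1-\wt\Gamma J)^{-1}=1+\Gamma(z_0)J$. If $(\tau_+,\tau_-)$ is the first row of this matrix, then
\[
N\scp v{w_+}=\Re\big(\tau_+N\scp{\wt v}{w_+}+\tau_-N\scp{\wt v}{w_-}\big).
\]
By \eqref{eq:tree}, on $\Bc$ the $\tau_\pm$ are smooth functions of $\wt\Gamma$ with bounded derivatives, and
\[
\Im\tau_+=-c_+\Im m(E_1)+O(M^{-1/4}),\qquad\tau_-=O(M^{-1/4}).
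\]
Given $(\wt A,\xi)$, the factor $\wt\Xi f(\wt X)$ is constant. We apply Proposition \ref{prop:replace}(ii) for $\wt A$, extended by linearity to the complex direction $\wt v$, to the functions $\tau_\pm\varpi(S)$, cut off smoothly away from the values taken on $\Bc$. The derivatives are now taken with $\wt A$ fixed.

The derivative of $\wt\Gamma$ is $O(|\eta_0W^\top\wt G(z_0)^2q|)=O(M^{-1/4})$, by (G1) and Cauchy's estimate. For the derivative of $S$ we use
\[
\eta_0\wt G(z_0)\wt G(z)=\frac{\eta_0}{z-z_0}\big(\wt G(z)-\wt G(z_0)\big),\qquad z=E_\alpha\pm\ii\eta .
\]
The fraction is $\ii+O(1/M)$ for $\alpha=1$, and negligible otherwise. Since $\scp q{\wt G(z_0)\xi}=O(M^{-1/4})$, we find
\[
\scp{\wt v}{\wt x(E_\alpha)}=\ii\,\one_{\alpha=1}\scp q{\wt x(E_1)}+O_\prec(M^{-1/4}),
\]
and the same holds for $\wt x'$. Up to $\mathrm{Err}$, the factor $N\scp v{w_+}\varpi(S)$ in $\mathcal I$ can thus be replaced by
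\[
c_-\,c_+\Im m(E_1)\Big(\wt X_l\,\partial_s\varpi(S)+\scp q{\wt x'(E_1)}\,\partial_{s'}\varpi(S)\Big).
\]
Averaging over $S$ with \eqref{eq:varkappa} gives
\begin{equation}\label{eq:drift}
\mathcal I=\varkappa c_+\Im m(E_1)\,\E\big[\one_{\Gd\cap\Ec}\,\Xi\,X_lf(X)\big]+\mathrm{Err}.
\end{equation}
Subtract \eqref{eq:drift} from \eqref{eq:diffusion}. Since $1/\varkappa\prec1$, a sufficiently large $M$ gives \eqref{eq:frozen}.
\end{proof}

\section{Proof of main results}\label{sec:proofs}

\subsection{Gaussian tails with relative error}
We keep the setting of Theorem \ref{theo:stein}. Let $\mathsf p(T)=\Pb(|g|>T)$ for a standard Gaussian $g$. Note that $\Et[1]=\Pb(\Gd\cap\Ec)$ does not depend on $\mathbf t$.

\begin{proposition}\label{prop:tails}
Let $1\le T_l\le C\sqrt{\log N}$.
\begin{itemize}
\item[\rm(i)] If $\sC-\mathrm{Id}$ is negligible on $\Gd\cap\Ec$, then
\[
\Et\Big[\chi\prod_l\one_{|X_l|>T_l}\Big]=\big(\Et[\chi]+O(K^{-1})\Et[1]\big)\prod_l\mathsf p(T_l)+O(N^{-D}).
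\]
\item[\rm(ii)] Let $r=1$ and fix $0<\sv<\sv'$. If $\sC_{11}\le\sv+o(1)$ on $\Gd\cap\Ec$, then
\[
\Et[\one_{|X_1|>T_1}]\le C\e^{-T_1^2/(2\sv')}\Et[1]+N^{-D}.
\]
\end{itemize}
\end{proposition}

\begin{proof}
Both hypotheses persist when $\mathbf t$ moves by $O(\log N)$. Suppose that, for all such $\mathbf t$,
\begin{equation}\label{eq:iterate}
\Et[F(X)]\le a\,\Et[1]+K^{-1}\sup_{|\mathbf t'-\mathbf t|_\infty\le3}\mathbf E_{\mathbf t'}[F(X)]+N^{-D}.
\end{equation}
Iterating $\lceil\log N\rceil$ times and using $F\le N^C$ then gives $\Et[F(X)]\le2a\,\Et[1]+3N^{-D}$.

For (i), let $F_l(x)=(1+\e^{(T_l^2-x^2)/2})^{-1}$ and $F(X)=\prod_lF_l(X_l)$. Consider functions $\varphi_l$ that are $O_\prec(F_l)$ together with their first two derivatives. Their Gaussian means satisfy $\bar\varphi_l\prec\e^{-T_l^2/2}\le2\inf F_l$. The function
\[
f_l(x)=-\e^{x^2/2}\int_x^\infty\big(\varphi_l(s)-\bar\varphi_l\big)\e^{-s^2/2}\dd s
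\]
solves $f_l'-xf_l=\varphi_l-\bar\varphi_l$. We have $f_l,f_l',f_l''\prec F_l$. For $|x|\le T_l$ this follows from the formula and the equation. For $|x|\ge T_l$ we have $F_l\ge\frac12$, and we use the classical bound $\|f_l\|_{C^2}\le C\|\varphi_l'\|_\infty$ of \cite[Lemma 2.4]{CGS11}.

Apply Theorem \ref{theo:stein} to $f_l(X_l)\prod_{l'<l}\bar\varphi_{l'}\prod_{l'>l}\varphi_{l'}(X_{l'})$ and sum over $l$. The sum telescopes, so
\[
\Big|\Et\Big[\chi\Big(\prod_l\varphi_l(X_l)-\prod_l\bar\varphi_l\Big)\Big]\Big|\le K^{-D}\sup_{|\mathbf t'-\mathbf t|_\infty\le3}\mathbf E_{\mathbf t'}[F(X)]+N^{-D}.
\]
With $\chi=1$ and $\varphi_l=F_l$, this is \eqref{eq:iterate} with $a\le K\prod_l\mathsf p(T_l)$. The right side is thus at most $2K^{1-D}\Et[1]\prod_l\mathsf p(T_l)+4N^{-D}$. Now take for $\varphi_l$ smooth upper and lower approximations of $\one_{|x|>T_l}$ at scale $K^{-2}$. They satisfy $\bar\varphi_l=(1+O(K^{-1}))\mathsf p(T_l)$, which proves (i).

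For (ii), let $g$ be odd and smooth, with $0\le g'\le1$ and $|g''|\le C$, equal to $x$ on $[-T_1,T_1]$, and constant on $[T_1+1,\infty)$. Let $F=\e^{g^2/(2\sv')}$ and $f=gF$. For a fixed $\sv''\in(\sv,\sv')$,
\[
xf-\sC_{11}f'\ge\big((1-\sv''/\sv')g^2-\sv''\big)F\ge F-C .
\]
Theorem \ref{theo:stein} gives \eqref{eq:iterate} with $a=C$, and Markov's inequality concludes.
\end{proof}

\subsection{Removing the regularization}
We need to know that eigenvalues are rarely very close. Let $\Delta=K^{-10}/N$.

\begin{lemma}\label{lem:gaps}
Uniformly for $\kappa N\le k\le(1-\kappa)N$, we have $\Pb(\Gd,\ \lambda_{k+1}-\lambda_k\le\Delta)\le CK^{-2}$. Moreover, outside a subset of $\Omega$ of probability $N^{-D}$, each such $\lambda_k$ has at most $(\log N)^{4/5}$ eigenvalues within distance $\Delta$.
\end{lemma}

\begin{proof}
Fix $E$, and let $n_E$ be the number of eigenvalues within $2\Delta$ of $E$. For $z=E+\ii\Delta$ put
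\[
\mathsf r=\frac{|\det(\wt A-z)|}{|\det(A-z)|}=|\det(J+\Gamma(z))| .
\]
The involution sends $\mathsf r$ to $1/\mathsf r$. We claim that there is $c>0$ such that, given any point of $\Gd$,
\begin{equation}\label{eq:ratio}
\Pb(\mathsf r\le K^{-20}/c)\le CK^{-13},\qquad\text{and}\qquad\Pb(\mathsf r\ge cK^{20})\ge c\quad\text{if }n_E\ge2 .
\end{equation}
By Proposition \ref{prop:replace}(i), applied to smooth cutoffs of $\mathsf r$, it suffices to prove this for
\[
\Gamma^\circ=\Gamma_0+\sum_j\mu_jg_jg_j^\top,\qquad\mu_j=\frac1{N(\lambda_j-z)}+O(1/L),
\]
where the $g_j=(g_j^+,g_j^-)$ are independent $\mathrm N(0,\diag(c_+,c_-))$ vectors.

If the quadratic part of a real quadratic polynomial in independent standard Gaussians has two eigenvalues at least $a>0$, then the polynomial has a density bounded by $C/a$. To see this, condition on the other directions, complete the squares, and use polar coordinates. By (G3), at least four indices have $\Re\mu_j\ge1/(3K)$. Now factor
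\[
\det(J+\Gamma^\circ)=Y_1Y_2,\qquad Y_1=1+\Gamma^\circ_{--},\qquad Y_2=-1+\Gamma^\circ_{++}-(\Gamma^\circ_{+-})^2/Y_1 .
\]
The density of $\Re Y_1$ is at most $CK$. Given the $g_j^-$, the quadratic part of $\Re Y_2$ differs from $\diag(\Re\mu_j)$ by a form of rank at most two. Its conditional density is therefore also at most $CK$. Hence
\[
\Pb(|Y_1Y_2|\le\epsilon)\le\E\big(CK\epsilon/|\Re Y_1|\big)^{3/4}\le CK^2\epsilon^{3/4},
\]
which gives the first bound in \eqref{eq:ratio}.

If $n_E\ge2$, two indices $j,j'$ have $|\mu_j|,|\mu_{j'}|\ge K^{10}/3$. Given the other variables, $\det(J+\Gamma^\circ)$ is a polynomial of degree four in $(g_j,g_{j'})$, with leading part $\mu_j\mu_{j'}\det(g_j,g_{j'})^2$. All norms on the space of such polynomials are equivalent, so the Paley--Zygmund inequality gives the second bound.

Let $\mathcal U\subset\{n_E\ge2\}$ and $\mathcal U'$ be sets of graphs such that, on $\Bc$, $A\in\mathcal U$ implies $\wt A\in\mathcal U'$. By \eqref{eq:ratio}, \eqref{eq:Bc} and the involution,
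\begin{equation}\label{eq:UU}
\Pb(\Gd\cap\mathcal U)\le C\,\Pb\big(\Bc,\ \mathsf r\ge cK^{20},\ \wt A\in\mathcal U'\big)+N^{-D}\le CK^{-13}\,\Pb(\Gd\cap\mathcal U')+N^{-D}.
\end{equation}
Interlacing gives $\lambda_{k-1}\le\wt\lambda_k\le\lambda_{k+1}$. By (G3) we may thus take
\[
\mathcal U=\{|\lambda_k-E|\le\Delta,\ \lambda_{k+1}-\lambda_k\le\Delta\},\qquad\mathcal U'=\{|\lambda_k-E|\le2K/N\}.
\]
Integrating \eqref{eq:UU} over $E$ proves the first assertion. We may also take $\mathcal U=\{n_E\ge j+2\}$ and $\mathcal U'=\{n_E\ge j\}$. Iterating gives $\Pb(\Gd,\ n_E\ge2j)\le K^{-j}+2N^{-D}$. The second assertion follows from a union bound over a grid of energies, since $(\log N)^{4/5}\log K\gg\log N$.
\end{proof}

\begin{lemma}\label{lem:regularization}
On $\Gd$, if $\chi(E)>0$, then there is a unique $j$ with $|\lambda_j-E|\le\eta'/2$, and
\[
\min_\pm\|x(E)\pm\sqrt Nu_j\|_\infty\le K^{-4}.
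\]
If $\kappa N\le k\le(1-\kappa)N$ and $E$ has density $\Theta_{k-1/2}$, then $\chi(E)=1$ and $j=k$ outside a subset of $\Gd$ of probability $O(1/K)$.
\end{lemma}

\begin{proof}
We use the expansion
\begin{equation}\label{eq:expand}
\eta\Im\psi(E)=\sum_ja_j\xi_ju_j,\qquad a_j=\frac{\eta^2}{(\lambda_j-E)^2+\eta^2}.
\end{equation}
If $\chi(E)>0$, then $\sum_j\eta'^2/((\lambda_j-E)^2+\eta'^2)<\frac32$. So at most one eigenvalue is within $\eta'/2$ of $E$, and the $a_j$ of the other eigenvalues sum to at most $8K^{-6}$. Also, the norm of \eqref{eq:expand} is at least $1/(K\sqrt N)$. The first claim now follows from (G2).

By Lemma \ref{lem:gaps}, outside probability $O(1/K)$ both gaps next to $\lambda_k$ exceed $\Delta$ and $|\xi_k|\ge10/(K\sqrt N)$. In that case, by \eqref{eq:sums},
\[
\Nc(E)=k-\frac12+\frac1\pi\arctan\frac{E-\lambda_k}\eta+o(1)\qquad\text{for }|E-\lambda_k|\le2\eta .
\]
Since $\arctan2>\pi/4$ and $\Nc$ is increasing, this range contains the support of $\Theta_{k-1/2}$. On it, $a_k\ge\frac15$ and $\eta'\Im\Tr G(E+\ii\eta')\le1+O(1/K)$. Hence $\chi(E)=1$.
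\end{proof}

\subsection{The extremal process}

\begin{proof}[Proof of Theorem \ref{theo:poisson}]
Take $t_\alpha=k_\alpha-\frac12$ and write $x_\alpha=x(E_\alpha)$. By Lemmas \ref{lem:good} and \ref{lem:regularization}, it suffices to prove the theorem with $x_\alpha$ in place of $\sqrt Nu_{k_\alpha}$. Let $T=\sqrt{b_N+x_0}$, so that $\e^{-T^2/2}=N^{-1+o(1)}$. Call $i$ a \emph{peak} of $x_\alpha$ if $|x_\alpha(i)|>T$.

Let $\mathcal D$ be the event that all peaks are regular, and that distinct peaks of the same vector are at distance more than $\sqrt{\log N}$. We first show that
\begin{equation}\label{eq:D}
\Pb(\Gd\setminus\mathcal D)\le N^{-c}.
\end{equation}
We apply Proposition \ref{prop:tails}(ii), with $\Ec$ specifying the local geometry, and sum over the vertices. There are three cases.
\begin{itemize}
\item At most $N^{1/2}$ vertices are irregular with $\mathsf c_{ii}\le\frac32$. Taking $\sv'=\frac85$, they contribute $N^{-1/8+o(1)}$.
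\item The other irregular vertices have bounded type. There are $O(\log^2N)$ of them and $\mathsf c_{ii}\le C$, so they contribute $N^{-c}$.
\item There are $N^{1+o(1)}$ pairs of distinct regular vertices at distance at most $\sqrt{\log N}$. If both are peaks, then $|\scp q{x_\alpha}|>T$ for one of $q=(e_i\pm e_j)/2$. By (c) and \eqref{eq:omega}, $\sC_{11}\le\frac12+\frac{\sqrt{d-1}}d+o(1)$. This is bounded away from one, so these pairs also contribute $N^{-c}$.
\end{itemize}

Now fix $\alpha_1,\dots,\alpha_r$ and intervals $J_1,\dots,J_r\subset(x_0,\infty]$. Consider the tuples $(i_1,\dots,i_r)$ of regular vertices with $\dist(i_l,i_{l'})>\sqrt{\log N}$ whenever $l\ne l'$ and $\alpha_l=\alpha_{l'}$. On $\Gd$ there are $(1+o(1))N^r$ such tuples. Let $Z$ count those for which $x_{\alpha_l}(i_l)^2-b_N\in J_l$ for all $l$. By (b), Proposition \ref{prop:tails}(i) applies to each tuple. Since $N\mathsf p(\sqrt{b_N+x})\to\e^{-x/2}$, taking differences of tails gives
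\begin{equation}\label{eq:factorial}
\E[\one_\Gd Z]\longrightarrow\prod_{l=1}^r\int_{J_l}\tfrac12\e^{-x/2}\dd x .
\end{equation}
In particular, the largest size of a $\sqrt{\log N}$-separated set of regular peaks of $x_\alpha$ has bounded moments on $\Gd$. Balls of that radius have $N^{o(1)}$ vertices, so $\E[\one_\Gd Z^2]\le N^{o(1)}$. By \eqref{eq:D} and the Cauchy--Schwarz inequality, \eqref{eq:factorial} remains true with $\Gd\cap\mathcal D$ in place of $\Gd$.

On $\mathcal D$, the constraints on a tuple of peaks only say that the vertices attached to the same vector are distinct. Thus, given the event $\Gd\cap\mathcal D$ of probability $1-o(1)$, all mixed factorial moments converge to those of independent Poisson processes. As $x_0$ is arbitrary, the first assertion follows.

For the second, let $i$ be a regular peak of $x_1$. Its ball of radius $n$ is a tree. Let $j$ lie in this ball and put $\omega=\omega_{\gamma_k}(\dist(i,j))$. If $|x_1(j)-\omega x_1(i)|>2\varepsilon|x_1(i)|$, then $|\scp q{x_1}|>(1+2\varepsilon^2)T$ for one of the vectors
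\[
q=e_i\pm\varepsilon(e_j-\omega e_i).
\]
By (c), $\sC_{11}\le1+\varepsilon^2+o(1)$. Proposition \ref{prop:tails}(ii) with $\sv'=1+2\varepsilon^2$ bounds the expected number of such pairs on $\Gd$ by $N^{-2\varepsilon^2+o(1)}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:gumbel}]
Apply Theorem \ref{theo:poisson} with $p=1$, along the sequence of indices achieving the maximum. The number of atoms in $(x,\infty]$ converges to a Poisson variable of mean $\e^{-x/2}$, and the event in the corollary says that this number is zero.
\end{proof}

\subsection{The largest entry over a spectral interval}

\begin{proof}[Proof of Theorem \ref{theo:uniform}]
\emph{Upper bound.} Let $A\in\Omega$ satisfy the second assertion of Lemma \ref{lem:gaps}, and suppose that $\sqrt N|u_k(i)|>T+1$ for some $\lambda_k\in I$. Consider the event that $\sqrt N|\xi_k|\ge1$, while $\sqrt N|\xi_j|\le(\log N)^{-C_0-2}$ for all other $j$ with $|\lambda_j-\lambda_k|\le\Delta$. There are at most $(\log N)^{4/5}$ such $j$, so this event has conditional probability $N^{-o(1)}$.

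If this event and $\Gd$ both hold, then \eqref{eq:expand} shows that $x(E)$ is within $o(1)$ of $\pm\sqrt Nu_k$ in sup-norm, for all $|E-\lambda_k|\le\eta$. This range has mass at least $\frac12$ under $\Nc'(E)\dd E=\int\Theta_t(E)\dd t\,\dd E$. Therefore, for an event $\Ec$ describing the neighborhood of $i$,
\[
\Pb\Big(\Omega\cap\Ec,\ \max_{\lambda_k\in I}\sqrt N|u_k(i)|>T+1\Big)\le N^{o(1)}\int\mathbf E_t\big[\one_{|x(E)(i)|>T}\big]\dd t+N^{-D},
\]
where the integral is over $t$ with $\dist(\gamma_t,I)=o(1)$. If $\sup_I\mathsf c_{ii}\le\sv+o(1)$ on $\Ec$ and $\sv'>\sv$, Proposition \ref{prop:tails}(ii) bounds the right side by
\[
N^{1+o(1)}\e^{-T^2/(2\sv')}\,\Pb(\Gd\cap\Ec)+N^{-D}.
\]
Fix $\varepsilon>0$ and sum over $i$. For the vertices with $\sup_I\mathsf c_{ii}\le1+\varepsilon$, take $\sv'=1+2\varepsilon$ and $T^2=(4+12\varepsilon)\log N$. The sum is $o(1)$. The other vertices belong to finitely many types, and there are $O(\log^2N)$ of them. For type $(\ell,h)$, take $\sv'=\sup_I\sv_{\ell,h}+\varepsilon$ and $T^2=2(\sv'+\varepsilon)\log N$. The sum is again $o(1)$. Since $\varepsilon$ is arbitrary, the upper bound follows.

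\emph{Lower bound.} We treat two cases together.
\begin{itemize}
\item $\mathcal V$ is the set of regular vertices, $\sv\equiv1$, and $\mathsf m=N$.
\item $\mathcal V$ is the set of vertices of a fixed type $(\ell,h)$ with $\sup_I\sv_{\ell,h}>2$, $\sv=\sv_{\ell,h}$, and $\mathsf m=C_{\ell,h}\log^2N$.
\end{itemize}
In both cases $|\mathcal V|\le\mathsf m$ on $\Gd$. Fix a small $\varepsilon>0$ and a compact interval $I'$ of positive length in the interior of $I$ on which $\sv\ge\sup_I\sv-\varepsilon$. Choose $n\asymp N^{1-\varepsilon}$ half-integers $t_1,\dots,t_n$ at mutual distance at least $N^\varepsilon$, with $\gamma_{t_s}\in I'$. Given $(A,\xi)$, sample independent energies $E_s$ with densities $\Theta_{t_s}$. Define $T$ by $\mathsf p:=\mathsf p(T)=N^{-1+2\varepsilon}/\mathsf m$, and let
\[
Z=\sum_{s=1}^n\chi(E_s)\sum_{i\in\mathcal V}\one\Big\{|x(E_s)(i)|>T\sqrt{\sv(\gamma_{t_s})}\Big\}.
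\]
We apply Proposition \ref{prop:tails}(i) with $\Ec=\{i,j\in\mathcal V\}$ and sum over $i,j$. With $r=1$, and using Lemma \ref{lem:regularization} for the mean of $\chi$, we get
\[
\E[\one_\Gd Z|\mathcal V|]\ge n\mathsf p\big(\E[\one_\Gd|\mathcal V|^2]-C\mathsf m^2/K\big).
\]
In $Z^2$ we bound $\chi$ by one. The proposition applies with $r=2$ to the terms with $s\ne s'$, and to those with $s=s'$ and $\dist(i,j)>\sqrt{\log N}$. In the remaining terms we keep only one indicator. This gives
\[
\E[\one_\Gd Z^2]\le(n\mathsf p)^2\big(\E[\one_\Gd|\mathcal V|^2]+C\mathsf m^2/K\big)+n\mathsf p\,\mathsf mN^{o(1)}.
\]
Since $n\mathsf p\,\mathsf m\asymp N^\varepsilon$, we conclude that
\[
\E\Big[\one_\Gd\Big(\frac Z{n\mathsf p}-|\mathcal V|\Big)^2\Big]\le\frac{C\mathsf m^2}K .
\]
In the first case $|\mathcal V|\ge\mathsf m/2$ on $\Gd$, and in the second $\mathsf m^2/K\to0$. So in both, $\Pb(\Gd,\ \mathcal V\ne\emptyset,\ Z=0)\to0$.

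If $Z>0$ and $\Gd$ holds, Lemma \ref{lem:regularization} provides $\lambda_j\in I$ with
\[
N\|u_j\|_\infty^2\ge(1-o(1))\,T^2\big(\sup\nolimits_I\sv-\varepsilon\big).
\]
Here $T^2\sim(4-4\varepsilon)\log N$ in the first case and $T^2\sim(2-4\varepsilon)\log N$ in the second. Only finitely many types have $\sup_I\sv_{\ell,h}>2$, and on $\Omega$ the type $(\ell,h)$ is present whenever the graph has a cycle of length $\ell$. Letting $\varepsilon\to0$ completes the proof.
\end{proof}

\appendix
\section{The entropy estimate}\label{app:entropy}

This appendix proves Lemma \ref{lem:deficit}. The counting method is that of \cite{BS19}, and the choice of noise and the cancellation \eqref{eq:cancel} appear in \cite{HHW26}. We give the argument because we need it for a polynomially large signal. Differential entropy is denoted by $\mathbf h$.

\begin{proof}[Proof of Lemma \ref{lem:deficit}]
Let $\mathsf Z=(\mathsf Z^\alpha)_{\alpha\le n}$ consist of independent centered Gaussian fields on the graph, with covariances
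\[
\sC^\alpha=\frac{\Im G(E_\alpha+\ii\sigma)}{\Im m(E_\alpha+\ii\sigma)},\qquad c\sigma\preceq\sC^\alpha\preceq C/\sigma .
\]
Put $\mathsf Y=\sqrt B\phi+\mathsf Z$. Let $\mathsf Y_\star=(\scp{O_B}{\mathbf e_i^\alpha}/\sqrt B)_{\alpha,i}$. This is $\sqrt B\phi$ on a random star, plus independent Gaussian noise $\mathsf Z_\star$ with covariances $\sC^\alpha_\star$. Let $\mathsf Y_e$ and $\mathsf Z_e$ be the coordinates with $i\in\{0,1\}$. The two mutual informations in the lemma are $\mathbf h(\mathsf Y_e)-\mathbf h(\mathsf Z_e)$ and $\mathbf h(\mathsf Y_\star)-\mathbf h(\mathsf Z_\star)$. It therefore suffices to prove
\begin{align}
\tfrac1N\mathbf h(\mathsf Z)&=\mathbf h(\mathsf Z_\star)-\tfrac d2\mathbf h(\mathsf Z_e)+O(\sigma),\label{eq:cancel}\\
\tfrac1N\mathbf h(\mathsf Z)&\le\mathbf h(\mathsf Y_\star)-\tfrac d2\mathbf h(\mathsf Y_e)+C\sigma .\label{eq:bethe}
\end{align}

For \eqref{eq:cancel} we treat each $\alpha$ separately. Differentiating in $z$ and comparing at infinity shows that
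\[
\int\log(z-x)\varrho_d(x)\dd x=-\log\zeta-\frac{d-2}2\log(1-\zeta^2).
\]
In the bulk, $|\zeta|^2=1/(d-1)$ and $|1-\zeta^2|^2=(d^2-E^2)/(d-1)^2$. Since $\sC^\alpha=(\sigma/\Im m)|A-z|^{-2}$, rigidity (G2) gives, for small $c_1$,
\[
\frac1N\log\det\sC^\alpha=\log\frac\sigma{\Im m}+\frac{d-2}2\log(d^2-E^2)-(d-1)\log(d-1)+O(\sigma).
\]
The Gram matrix of the $\mathbf n_i$ has the eigenvalue $|\mathbf n_*|^2/d$ once, and $\frac d{d-1}+O(\sigma)$ with multiplicity $d-1$. By \eqref{eq:simplex},
\[
\det\sC_\star=\frac\sigma{\Im m}\,(1-\rho^2)^{d-1}\frac{d^{d-2}}{(d-1)^{d-1}}\,(1+O(\sigma)).
\]
The covariance on an edge has determinant $1-\rho^2$, and $\rho=E/d+O(\sigma)$. These three formulas give \eqref{eq:cancel}.

For \eqref{eq:bethe}, let $[\,\cdot\,]$ denote coordinatewise rounding to $\sigma\mathbb Z$. For a random vector $Y\in\R^k$, the quantity
\begin{equation}\label{eq:round}
\mathbf H([Y])+k\log\sigma-\mathbf h(Y)
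\end{equation}
is the relative entropy of its density with respect to the cell averages of that density, so it is nonnegative. By the logarithmic Sobolev inequality on each cell, it is at most $C\sigma^2$ times the Fisher information of $Y$. For $\mathsf Y_\star$ it is thus $O(\sigma)$, because $\sC_\star\succeq c\sigma$.

Let $y$ be $[\mathsf Y]$, clipped to $[-1/\sigma,1/\sigma]$. Since $\sqrt B\|\phi^\alpha\|_\infty\le\sigma^{-3/4}$, Gaussian tails show that clipping changes the entropies and laws below by $O(N^{-D})$. The labelling $y$ uses at most $(3\sigma^{-2})^n\le Q$ symbols. Conditioning on $\nu_y$, which takes $\e^{O(\sqrt N\log N)}$ values, and using (G4), we get
\begin{equation}\label{eq:count}
\mathbf H(y)\le N\,\E\Big[\mathbf H(\nu_y)-\frac d2\mathbf H(\nu^e_y)\Big]+2N^{2/3}.
\end{equation}
By concavity, $\E\mathbf H(\nu_y)\le\mathbf H(\E\nu_y)$. By (G1), the covariance of $\mathsf Z^\alpha$ on the star of a regular vertex is within $N^{-c'}$ of $\sC_\star^\alpha$, for some $c'>0$ independent of $c_1$. For small $c_1$, the measure $\E\nu_y$ is therefore within $\sigma^2$ of the law of $[\mathsf Y_\star]$ in total variation.

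For the edge term we need concentration. The maximal correlation of two jointly Gaussian vectors is their largest canonical correlation \cite{KR60}. Hence two events, determined by $\mathsf Z$ on edges $\mathsf e$ and $\mathsf e'$ respectively, have covariance at most $C\sigma^{-1}\sum_\alpha\sum_{i\in\mathsf e,j\in\mathsf e'}|\sC^\alpha_{ij}|$. Since
\[
\frac1{N^2}\sum_{i,j}|\sC^\alpha_{ij}|\le\frac{\|\sC^\alpha\|}{\sqrt N},
\]
each entry of $\nu_y^e$ has variance $O(\sigma^{-2}N^{-1/2})$. For small $c_1$, the expected total variation distance from $\nu_y^e$ to the law of $[\mathsf Y_e]$ is then at most $2\sigma^2$.

Two laws on $\sigma^{-C}$ points at total variation distance $\epsilon$ have entropies that differ by $O(\epsilon\log\frac1{\epsilon\sigma})$. So \eqref{eq:count} becomes
\[
\frac1N\mathbf H([\mathsf Y])\le\mathbf H([\mathsf Y_\star])-\frac d2\mathbf H([\mathsf Y_e])+C\sigma .
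\]
Use the nonnegativity of \eqref{eq:round} for $\mathsf Y$ and $\mathsf Y_e$, and its upper bound for $\mathsf Y_\star$. The multiples of $\log\sigma$ cancel, because $n=n(d+1)-\frac d2\cdot2n$. Since $\mathbf h(\mathsf Y)=\mathbf h(\mathsf Z)$, this proves \eqref{eq:bethe}.
\end{proof}

\end{document}
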